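\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\K}{{\cal K}}
\newcommand{\M}{{\cal M}}
\newcommand{\Lo}{{\cal L}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent{\it Proof.}\quad}
\newcommand{\eop}{\hfill$\Box$\vspace{.2cm}}

\begin{document}

\begin{center}{\Large\bf
Sharp Estimates for \\[2mm] Dunkl's Integral Kernels}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{5mm}

\begin{quote}
We determine, up to constant factors, the size of the Dunkl kernel of an
arbitrary finite reflection group. For complex values of both arguments, and
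multiplicities with non-negative real part, the largest modulus of the kernel
on an orbit is comparable to an explicit elementary function, uniformly up to
all reflecting hyperplanes. For real arguments and non-negative multiplicities
we give matching upper and lower bounds for the kernel itself, in every pair of
Weyl chambers. This proves the conjecture of Graczyk and Sawyer on the
generalized Bessel function, and gives the exact order of the Dunkl heat
kernel. The leading asymptotic term is obtained with a uniform error of the
best possible order. In types $A$ and $B$ the results apply to the series in
non-symmetric Jack polynomials constructed by Baker and Forrester. The upper
bounds rest on a family of formal projectors, indexed by double cosets, whose
coefficients have no poles on the walls belonging to the coset.
\end{quote}

\section{Introduction}

The Dunkl kernel takes the place of the exponential function in the harmonic
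analysis associated with a finite reflection group. Let $R\subset\rr^n$ be a
reduced root system, not necessarily crystallographic, with
$\inn{\beta}{\beta}=2$ for all roots. Let $W$ be the group generated by the
reflections $s_\beta$, and let $k$ be a $W$-invariant function on $R$ with
$\re k_\beta\ge0$. We extend $\inn{\cdot}{\cdot}$ bilinearly to $\cc^n$, write
$\beta(x):=\inn{\beta}{x}$, and let sums and products over $\beta$ run over a
positive system $R_+$. The kernel is the unique entire solution
\cite{dunkl91,opdam} of
\begin{equation}\label{def}
\partial_\xi\K(x;y)+\sum_\beta k_\beta\frac{\beta(\xi)}{\beta(x)}
\Big(\K(x;y)-\K(s_\beta x;y)\Big)=\inn{\xi}{y}\,\K(x;y),\qquad \K(0;y)=1,
\end{equation}
where $\partial_\xi$ is the derivative with respect to $x$ in the direction
$\xi$.

For the symmetric group with $k=1/\alpha$, the main theorem of Baker and
Forrester \cite[Theorem 3.8]{bf} shows that (\ref{def}) is solved by a series
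$\K_A(x;y)$ bilinear in the non-symmetric Jack polynomials. They also give a
type $B$ counterpart $\K_B$. From the series they deduce
$|\K_A(x;y)|\le\exp(n\max|x_i|\max|y_i|)$, and by comparing two Green functions
at small times they arrive at the leading behaviour of $\K_A$ for large real
arguments. Our aim is to find the true size of the solution of (\ref{def}), for
all groups and all arguments. The answer is expressed through
\begin{equation}\label{mdef}
m(x,y):=\prod_\beta\big(1+|\beta(x)\beta(y)|\big)^{-\re k_\beta},\qquad
M(x,y):=e^{\re\inn{x}{y}}\,m(x,y).
\end{equation}
Throughout, $C$ and $c$ are positive constants depending only on $R$ and $k$,
and $f\asymp g$ means $cg\le f\le Cg$.

The basic general estimate is de Jeu's bound
$|\K(x;y)|\le|W|^{1/2}\max_we^{\re\inn{x}{wy}}$ \cite{dejeu}. Asymptotics and
finer bounds in cones away from the walls are given in refs.~\cite{rdj,amri}.
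Graczyk and Sawyer \cite{gs1,gs2} conjectured that, for $k\ge0$ and real $x,y$
in the same closed chamber, the Bessel function
$J(x;y):=|W|^{-1}\sum_w\K(x;wy)$ satisfies $J\asymp M$, and they proved this in
type $A$. Two-sided bounds for $\K$ itself are known for $A_2$ \cite{gs3} and
for the dihedral groups \cite{at}. For general groups Dziuba\'nski and Hejna
\cite{dh} have upper and lower bounds for the heat kernel, but the exponential
rates in the two bounds differ.

The behaviour for imaginary arguments is a question going back to Dunkl
\cite{dunkl92}. Recently Langen \cite{langen}, extending work of Clerc
\cite{clerc} on Cartan motion groups, showed that for fixed regular $y$ the
function $\K(ix;y)$ is $O(\prod_\beta(1+|\beta(x)|)^{-\re k_\beta})$ on
$\rr^n$. He also allows a real part in the spectral parameter, and he lists
sharp estimates as an open problem. For $k\ge0$, Chang, Li, Wen and Wu
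\cite{clww} proved that the implied constant is at most
$C\prod_\beta|\beta(y)|^{-k_\beta}$ when $|y|=1$, a quantity which becomes
infinite on the walls. Upper bounds which retain the individual root factors in
both variables were found by Li \cite{li} for spherical functions on
$SL(3,\rr)$, and by Li and Zhang \cite{lz} for Weyl alternants (the case
$k=1$).

In Section 2 we write (\ref{def}) as a first order system and construct formal
projectors for it. These are used in Section 3 to prove the upper half of our
main result (Theorem \ref{main}),
\begin{equation}\label{intro}
\max_{w\in W}|\K(x;wy)|\asymp\max_{w\in W}M(x,wy)
\qquad\mbox{for all } x,y\in\cc^n .
\end{equation}
The upper bound leads to a uniform asymptotic formula (Theorem \ref{asym}), and
the latter to the lower half of (\ref{intro}). In Section 4 the arguments are
real and $k\ge0$. There we determine the order of each $\K(x;wy)$ separately
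(Theorem \ref{real}), prove the conjecture of Graczyk and Sawyer, and return to
$\K_A$ and $\K_B$. We do not make the constants explicit, and we do not treat
multiplicities with negative real part.

\section{The first order system}

We begin with the known properties of the kernel which will be needed
\cite{dunkl91,opdam,dejeu}. It is entire in $(x,y)$, is holomorphic in $k$ near
the set $\re k\ge0$, and satisfies
$$
\K(x;y)=\K(y;x)=\K(wx;wy),\qquad \K(tx;y)=\K(x;ty).
$$
It is positive when $k\ge0$ and $x,y$ are real \cite{ros99}. Put
$k'_\beta:=\re k_\beta$, $\gamma:=\sum_\beta k_\beta$ and $\gamma':=\re\gamma$,
and let $e$ be the identity of $W$. We call $x\in\cc^n$ regular if
$\beta(x)\ne0$ for all roots, and write $|x|$ for its Hermitian norm.

Give $\cc^W$ the standard Hermitian product $(\cdot,\cdot)$, and define
$$
F(x,y):=\big(\K(x;wy)\big)_{w\in W},\qquad z_w:=\inn{x}{wy},\qquad
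(S_\beta g)_w:=g_{s_\beta w},
$$
$$
Z:={\rm diag}(z_w),\quad Z_\xi:={\rm diag}\big(\inn{\xi}{wy}\big),\quad
A:=\sum_\beta k_\beta S_\beta,\quad
A_\xi:=\sum_\beta k_\beta\frac{\beta(\xi)}{\beta(x)}S_\beta .
$$
Both $A$ and $A_\xi$ have zero diagonal, and $A$ commutes with every $S_\beta$
because $k$ is invariant. We also have
\begin{equation}\label{basic}
z_w-z_{s_\beta w}=\beta(x)\beta(wy),\qquad
\big((1-S_\beta)g,g\big)=\frac12\sum_w|g_w-g_{s_\beta w}|^2\ge0 .
\end{equation}
In this notation (\ref{def}) reads
\begin{equation}\label{sys}
\partial_\xi F=Z_\xi F-\sum_\beta k_\beta\frac{\beta(\xi)}{\beta(x)}
(1-S_\beta)F ,
\end{equation}
and along a ray it gives
\begin{equation}\label{ray}
\Lo\,F(tx,y)=0,\qquad \Lo:=\frac{d}{dt}-Z-\frac{A-\gamma}{t}.
\end{equation}
Systems of this kind underlie refs.~\cite{opdam,dejeu,rdj,langen,clww}. A
reading of (\ref{ray}) in terms of a Markov chain on $W$ is given in
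\cite{jjlw}.

\subsection{Formal projectors}

Formal block diagonalization at an irregular singular point is classical
\cite{wasow}. So is the use of a compatible equation in the parameters to
remove small denominators (compare \cite{cdg}). What we need in addition is an
estimate which is uniform near the walls.

\begin{lemma}\label{formal}
For each function $f:W\to\cc$ there is a unique formal series
$\widehat f=\sum_{j\ge0}f^{(j)}t^{-j}$, whose coefficients are matrices of
rational functions of $(x,y)$, such that $f^{(0)}={\rm diag}(f)$ and
\begin{equation}\label{lax}
\partial_t\widehat f=[Z+A/t,\widehat f\,].
\end{equation}
The map $f\mapsto\widehat f$ is linear and multiplicative, and $\widehat1$ is
the identity. Moreover, for all $\xi\in\cc^n$ and $j\ge0$,
\begin{equation}\label{recx}
[Z_\xi,f^{(j+1)}]=\partial_\xi f^{(j)}-[A_\xi,f^{(j)}].
\end{equation}
\end{lemma}
\pf Equation (\ref{lax}) says that $[Z,f^{(0)}]=0$ and
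\begin{equation}\label{rect}
[Z,f^{(j+1)}]=-jf^{(j)}-[A,f^{(j)}],\qquad j\ge0 .
\end{equation}
The $z_w$ are distinct polynomials, so the first condition means that $f^{(0)}$
is diagonal. The off-diagonal part of (\ref{rect}) determines the off-diagonal
part of $f^{(j+1)}$. The diagonal part of (\ref{rect}) is
\begin{equation}\label{diag}
jf^{(j)}_{ww}=-[A,f^{(j)}]_{ww},
\end{equation}
and here the right hand side involves only off-diagonal entries of $f^{(j)}$.
Thus (\ref{diag}) is automatic for $j=0$, and fixes the diagonal of $f^{(j)}$
for $j\ge1$. Hence a solution of (\ref{lax}) exists for, and is determined by,
any diagonal of its constant term. Linearity and multiplicativity follow from
this uniqueness.

By (\ref{basic}) we have $[Z,A_\xi]=[Z_\xi,A]$. Also $[A,A_\xi]=0$ and
$\partial_\xi Z=Z_\xi$. Therefore $\partial_t-Z-A/t$ commutes with
$\partial_\xi-tZ_\xi-A_\xi$, and so
$$
Y:=\partial_\xi\widehat f-[tZ_\xi+A_\xi,\widehat f\,]
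$$
is another solution of (\ref{lax}). It contains no positive power of $t$, and
its constant term $-[Z_\xi,f^{(1)}]-[A_\xi,f^{(0)}]$ has zero diagonal. Hence
$Y=0$, which is (\ref{recx}). \eop

\begin{prop}\label{poles}
The $f^{(j)}$ are holomorphic wherever $x$ and $y$ are both regular. Suppose
that $|f|\le1$ and that, for some subsets $R',R''$ of $R$ closed under
$\beta\mapsto-\beta$,
$$
f(s_\beta w)=f(w)\quad(\beta\in R'),\qquad
f(ws_\beta)=f(w)\quad(\beta\in R'')
$$
for all $w$. Let $x,y$ be regular, with $|\beta(x)|\ge r$ for $\beta\notin R'$
and $|\beta(y)|\ge r'$ for $\beta\notin R''$. Then
\begin{equation}\label{coef}
\|f^{(j)}(x,y)\|\le C_j\,(rr')^{-j},
\end{equation}
where $C_j$ depends only on $j$, $R$ and $k$.
\end{prop}
\pf We first prove holomorphy, together with (\ref{coef}) for
$R'=R''=\emptyset$, by induction on $j$. For $w\ne v$, (\ref{recx}) gives
\begin{equation}\label{entry}
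\inn{\xi}{wy-vy}\,f^{(j+1)}_{wv}
=\big(\partial_\xi f^{(j)}-[A_\xi,f^{(j)}]\big)_{wv}.
\end{equation}
The fixed space of $w^{-1}v$ lies in a reflecting hyperplane, so
$|wy-vy|\ge cr'$. At the given point choose a unit vector $\xi$ with
$\inn{\xi}{wy-vy}=|wy-vy|$. Cauchy's inequality on a disc of radius $cr$,
together with $\|A_\xi\|\le C/r$, bounds the right hand side of (\ref{entry})
by a constant times $r^{-1}(rr')^{-j}$. This proves both claims for the
off-diagonal entries of $f^{(j+1)}$, and (\ref{diag}) gives them for the
diagonal. In particular the denominators of $f^{(j)}$ are products of the
linear forms $\beta(x)$ and $\beta(y)$.

Next we show that $\beta(x)$ does not occur in these denominators if
$\beta\in R'$. Conjugation by $S_\beta$ fixes $A$ and $f^{(0)}$, and has the
same effect on $Z$ as replacing $x$ by $s_\beta x$. By uniqueness,
$$
f^{(j)}(s_\beta x,y)=S_\beta f^{(j)}(x,y)S_\beta .
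$$
Suppose $f^{(j)}$ has no pole along $\beta(x)=0$. Then $[S_\beta,f^{(j)}]$
vanishes on that hyperplane, so $[A_\xi,f^{(j)}]$ has no pole along it. By
(\ref{entry}) and (\ref{diag}), neither has $f^{(j+1)}$. The permutation
$w\mapsto w^{-1}$ of the basis of $\cc^W$ fixes $A$ and interchanges $x$ and
$y$ in $Z$. So in the same way $\beta(y)$ does not occur if $\beta\in R''$.

Finally, fix $\xi_0\in\rr^n$ with $|\beta(\xi_0)|\ge1$ for all roots. For a
small constant $\epsilon$ we have $|\beta(x+\zeta\xi_0)|\ge r/2$ whenever
$|\zeta|\le\epsilon r$ and $\beta\notin R'$. There are at most $|R_+|$ numbers
$|\beta(x)/\beta(\xi_0)|$, so some $\rho\in(0,\epsilon r]$ is at distance at
least $cr$ from all of them. On the circle $|\zeta|=\rho$ we then have
$|\beta(x+\zeta\xi_0)|\ge cr$ for every root. Choose $\rho'$ similarly for $y$.
The function $f^{(j)}(x+\zeta\xi_0,y+\zeta'\xi_0)$ is holomorphic on the closed
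bidisc with radii $\rho,\rho'$, and the first part of the proof applies on its
distinguished boundary. The maximum principle gives (\ref{coef}). \eop

\subsection{Scales and blocks}

Fix regular $x,y\in\cc^n$. The real span of the roots with $|\beta(x)|\le r$
grows with $r$. Let $r_1<r_2<\cdots$ be the values of $r$ at which it jumps,
let $U_a$ be the span for $r=r_a$, and put $U_0:=0$. Denote by $x^a$ the
orthogonal projection of $x$ on the complexification of
$U_a\cap U_{a-1}^\perp$. Since $R$ is finite,
$$
|x^a|\le Cr_a,\qquad r_a\le|\beta(x)|\le Cr_a\quad
\mbox{for roots }\beta\in U_a\setminus U_{a-1}.
$$
Let $G_a$ be the group generated by the reflections in the roots lying in
$U_a$. Define $r'_b$, $U'_b$, $y^b$ and $G'_b$ in the same way from $y$.

Label the pairs $(a,b)$ by $p=1,2,\dots,\bar p$, where $\bar p\le n^2$, so that
the numbers $\tau_p:=r_ar'_b$ are non-increasing. Put $\tau_{\bar p+1}:=0$. If
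$p$ labels $(a,b)$, set
$$
X_p(w):=G_{a-1}\,w\,G'_{b-1},\qquad B_p(w):=X_1(w)\cap\dots\cap X_p(w),
\qquad B_0(w):=W .
$$
The sets $B_p(w)$ will be called the blocks of level $p$. They form a partition
of $W$, which is refined as $p$ increases.

We say that $\beta$ has type $p$ at $w$ if $\beta\in U_a\setminus U_{a-1}$ and
$w^{-1}\beta\in U'_b\setminus U'_{b-1}$. In that case
$|\beta(x)\beta(wy)|\asymp\tau_p$. Let $d_p(w)$ be the sum of $k'_\beta$ over
the positive roots of type $p$ at $w$. Then
\begin{equation}\label{mprod}
\sum_pd_p(w)=\gamma',\qquad m(x,wy)\asymp\prod_p\max(1,\tau_p)^{-d_p(w)} .
\end{equation}

\begin{lemma}\label{blocks}\hfill\\
(a) The function $d_p$ is constant on each $X_p(w)$.\\
(b) If $v$ and $w$ lie in the same block of level $p$, then
$|z_v-z_w|\le C\tau_{p+1}$.\\
(c) If $\beta$ has type $p$ at $w$, then $s_\beta w\notin X_p(w)$.\\
(d) For a block $B$ of level $p\ge1$, with indicator function $1_B$, we have
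$\|1_B^{(j)}\|\le C_j\tau_p^{-j}$.\\
(e) We have
$m(x,s_\beta wy)\le C(1+|z_w-z_{s_\beta w}|)^{\gamma'}m(x,wy)$.
\end{lemma}
\pf (a) The group $G_{a-1}$ preserves $k$ and $U_a\setminus U_{a-1}$, and the
corresponding statement holds for $G'_{b-1}$.

(b) Up to a term independent of $w$ we have $z_w=\sum_{a,b}\inn{x^a}{wy^b}$.
The term with label $j$ is $O(\tau_j)$. It is constant on each $X_j(w)$, since
$G_{a-1}$ fixes $x^a$ and $G'_{b-1}$ fixes $y^b$.

(c) Choose $\xi\perp U_{a-1}$ with $\beta(\xi)\ne0$, and $\eta\perp U'_{b-1}$
with $\beta(w\eta)\ne0$. The function $v\mapsto\inn{\xi}{v\eta}$ is constant on
$X_p(w)$, and by (\ref{basic}) it takes different values at $w$ and
$s_\beta w$.

(d) If $i$ labels $(a,b)$, then Proposition \ref{poles} applies to the
indicator of $X_i(w)$ with $R'=R\cap U_{a-1}$, $R''=R\cap U'_{b-1}$, $r=r_a$
and $r'=r'_b$. Now multiply the series for $i=1,\dots,p$ and use
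$\tau_i\ge\tau_p$.

(e) Let $\beta$ have type $p$ at $w$, where $p$ labels $(a,b)$. If $j$ labels
$(a',b')$ and $\tau_j>\tau_p$, then $a'>a$ or $b'>b$. Thus
$s_\beta\in G_{a'-1}$ or $w^{-1}s_\beta w\in G'_{b'-1}$, and so
$d_j(s_\beta w)=d_j(w)$ by (a). The remaining factors in (\ref{mprod}) change
by at most $\max(1,\tau_p)^{\gamma'}$ in total. \eop

By continuity, (e) holds for all $x,y\in\cc^n$.

\section{The complex case}

In this section $x,y\in\cc^n$, and $\M(x,y):=\max_wM(x,wy)$.

\subsection{The upper bound}

Let $x$ and $y$ be regular. The idea is to follow $F(tx,y)$ as $t$ increases,
splitting it into its components on the blocks of level $p$ when $t\tau_p$
becomes large.

Fix an integer $N\ge\gamma'+1$. For a block $B$ put
$$
Q_B(t):=\sum_{j=0}^N1_B^{(j)}t^{-j},
$$
and write $1_B$ also for the diagonal matrix $1_B^{(0)}$. Set $t_0:=0$ and
$t_p:=T/\tau_p$, where $T\ge1$ is a large constant. If $B$ has level $p\ge1$,
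then for $t\ge t_p$
\begin{equation}\label{Q}
\|Q_B-1_B\|\le\frac{t_p}{2t},\qquad
\|Q_B^2-Q_B\|\le C\Big(\frac{t_p}{t}\Big)^N,\qquad
\|[\Lo,Q_B]\|\le\frac Ct\Big(\frac{t_p}{t}\Big)^N .
\end{equation}
These follow from Lemma \ref{blocks}(d). For the first we choose $T$ large
enough, and for the second we use that $\widehat{1_B}$ is idempotent. For the
third, (\ref{rect}) gives
$[\Lo,Q_B]=-t^{-N-1}\big(N1_B^{(N)}+[A,1_B^{(N)}]\big)$.

Fix $w\in W$, and abbreviate $B_p=B_p(w)$, $d_p=d_p(w)$ and $Q_p=Q_{B_p}$.
Define
$$
u_0(t):=F(tx,y),\qquad u_p(t):=Q_p(t)\,u_{p-1}(t)\quad(t\ge t_p).
$$
With $\mu_p:=\max_{v\in B_p}\re z_v$, introduce the comparison functions
$$
P_p(t):=e^{t\mu_p}\prod_{j=1}^p\Big(\frac{t_j}{t}\Big)^{d_j},\qquad
H_p(t):=P_p(t)+\sum_{i=1}^p\Big(\frac{t_i}{t}\Big)^{N-1}P_{i-1}(t).
$$

\begin{lemma}\label{piece}
For $t\ge t_p$ we have $\|u_p(t)\|\le CH_p(t)$.
\end{lemma}
\pf By (\ref{basic}) and (\ref{ray}),
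$\frac12(\|u_0\|^2)'\le\mu_0\|u_0\|^2$. This gives the case $p=0$, which is de
Jeu's bound. Now let $p\ge1$, assume the result for smaller indices, and take
$t\ge t_p$. Put
$$
\phi_i:=\Big(\frac{t_i}{t}\Big)^{N-1}\frac{P_{i-1}}{P_p}\quad(1\le i\le p),
\qquad\phi:=\sum_{i=1}^p\phi_i ,
$$
so that $H_p=(1+\phi)P_p$. The induction hypothesis and $t_j\le t_p$ give
\begin{equation}\label{source}
\rho:=\sum_{j=1}^p\Big(\frac{t_j}{t}\Big)^N\|u_{j-1}\|
\le C\,\frac{t_p}{t}\,\phi P_p .
\end{equation}
{}From $\Lo u_j=[\Lo,Q_j]u_{j-1}+Q_j\Lo u_{j-1}$ and (\ref{Q}) we obtain
$\|\Lo u_p\|\le C\rho/t$.

Write $B=B_p$, $g=1_Bu_p$ and $g^\perp=u_p-g$. Since
$g^\perp=(Q_p-1_B)u_p+(Q_p-Q_p^2)u_{p-1}$, (\ref{Q}) shows that
\begin{equation}\label{perp}
\|g^\perp\|\le\frac{t_p}{t}\|g\|+C\rho .
\end{equation}
The matrices $1_B$ and $Z$ commute, so
$$
g'=Zg+\frac1t1_B(A-\gamma)g+\frac1t1_BAg^\perp+1_B\Lo u_p .
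$$
Now $g$ is supported on $B$. By (\ref{basic}) and Lemma \ref{blocks}(a),(c),
$$
\re\big((A-\gamma)g,g\big)\le-\sum_{v\in B}|g_v|^2
\sum_{\beta:\,s_\beta v\notin B}k'_\beta\le-(d_1+\dots+d_p)\|g\|^2 .
$$
Also $\re(Zg,g)\le\mu_p\|g\|^2$, while $P_p'/P_p=\mu_p-(d_1+\dots+d_p)/t$.
Together with (\ref{source}) and (\ref{perp}), this shows that
$\nu:=\|g\|/P_p$ satisfies
$$
(\nu^2)'\le C\,\frac{t_p}{t^2}\,(\nu^2+\phi^2).
$$
At the initial time, $\nu(t_p)\le CH_{p-1}(t_p)/P_p(t_p)=C\phi(t_p)$. Since
$t_p/t^2$ has integral $1$ over $[t_p,\infty)$, Gronwall's inequality gives
$\nu(t)\le C\max_{[t_p,t]}\phi$.

To bound this maximum, observe that $\log\phi_i$ is the sum of
$t(\mu_{i-1}-\mu_p)$ and an affine function of $\log t$. As
$\mu_{i-1}\ge\mu_p$, it is a convex function of $\log t$ on $t>0$. By Lemma
\ref{blocks}(b) we have $\mu_{i-1}-\mu_p\le C\tau_i$, and therefore
$$
\phi_i(t_i)=e^{t_i(\mu_{i-1}-\mu_p)}\prod_{j=i}^p
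\Big(\frac{t_i}{t_j}\Big)^{d_j}\le C .
$$
Hence $\phi_i\le C+\phi_i(t)$ on $[t_i,t]$, an interval which contains
$[t_p,t]$. Thus $\nu\le C(1+\phi)$, that is $\|g\|\le CH_p$. The result follows
from (\ref{perp}) and (\ref{source}). \eop

\begin{prop}\label{upper}
For all $x,y\in\cc^n$ we have $\|F(x,y)\|\le C\M(x,y)$.
\end{prop}
\pf By continuity we may assume that $x$ and $y$ are regular. Let $q\ge0$ be
the largest index with $t_q\le1$, and evaluate all functions at $t=1$. Since
$\tau_{q+1}<T$, (\ref{mprod}) and Lemma \ref{blocks}(b) give
$$
m(x,vy)\asymp\prod_{j\le q}t_j^{d_j(v)}\quad(v\in W),\qquad
P_q\asymp M(x,wy).
$$
For $1\le i\le q$ choose $v\in B_{i-1}$ with $\re z_v=\mu_{i-1}$. Then
$d_j(v)=d_j$ for $j<i$, and so
$$
M(x,vy)\asymp P_{i-1}\prod_{j=i}^qt_j^{d_j(v)}\ge t_i^{\gamma'}P_{i-1}
\ge t_i^{N-1}P_{i-1}.
$$
Consequently Lemma \ref{piece} yields, for every choice of $w$,
\begin{equation}\label{final}
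\|u_q\|\le C\M,\qquad t_p^N\|u_{p-1}\|\le C\M\quad(1\le p\le q).
\end{equation}

The vector $u_p$ depends on $w$ only through the block $B=B_p(w)$, so we may
denote it by $u_{p,B}$. Let $\Sigma_p$ be the sum of the $u_{p,B}$ over all
blocks of level $p$. By linearity, $Q_B$ is the sum of the $Q_{B'}$ over the
blocks $B'\subset B$ of level $p+1$. Hence, for $p<q$,
$$
\Sigma_p-\Sigma_{p+1}=\sum_B(1-Q_B)u_{p,B}.
$$
This vanishes for $p=0$. For $p\ge1$ each term has the form
$(Q_B-Q_B^2)u_{p-1}$, and is $O(\M)$ by (\ref{Q}) and (\ref{final}). Since
$\Sigma_0=F$ and $\Sigma_q=O(\M)$, the proof is complete. \eop

The constants so far can be chosen to depend only on $R$ and an upper bound for
$|k|$. This will be used in the next proof.

\subsection{Asymptotic behaviour}

Let
$$
c_k:=(2\pi)^{-n/2}\int_{\rr^n}e^{-|x|^2/2}\prod_\beta|\beta(x)|^{2k_\beta}\,dx
$$
be the Macdonald--Mehta integral, which is non-zero for $\re k\ge0$
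\cite{dejeu}. When the numbers $\beta(x)\beta(y)$ are non-zero and have
non-negative real part, define, with principal powers,
$$
\Theta(x,y):=e^{-\inn{x}{y}}\,\K(x;y)\prod_\beta
\big(\beta(x)\beta(y)\big)^{k_\beta}.
$$
R\"osler and de Jeu \cite{rdj} proved that
\begin{equation}\label{rdj}
\lim_{t\to+\infty}\Theta(tx,y)=c_k
\end{equation}
when $k\ge0$ and $x,y$ are real points of the same open chamber. We extend this
to a uniform statement.

\begin{thm}\label{asym}
Let $x,y\in\cc^n$ be regular, with $\re\inn{x}{y}\ge\re\inn{x}{wy}$ for all
$w\in W$. Then
\begin{equation}\label{rate}
|\Theta(x,y)-c_k|\le C\sum_\beta\frac1{|\beta(x)\beta(y)|}.
\end{equation}
\end{thm}
\pf Let $\Omega$ be the open set on which $\re\inn{x}{y-wy}>0$ for all
$w\ne e$. On $\Omega$ the numbers $\delta_\beta:=\beta(x)\beta(y)$ have
positive real part. Note that
\begin{equation}\label{conj}
\re\inn{\bar y}{y-wy}=\frac12|y-wy|^2 .
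\end{equation}
So for each regular $y$, the set of $x$ with $(x,y)\in\Omega$ is a convex cone
containing $\bar y$. The regular points of $\cc^n$ form a connected set, and
therefore $\Omega$ is connected. If $(x,y)$ satisfies the hypothesis of the
theorem, then $(x+\epsilon\bar y,y)\in\Omega$ for $\epsilon>0$. Thus it
suffices to prove (\ref{rate}) on $\Omega$.

For $(x,y)\in\Omega$ put
$V(t):=e^{-tz_e}\prod_\beta(t\delta_\beta)^{k_\beta}F(tx,y)$, so that
$V_e(t)=\Theta(tx,y)$. The product $\prod_\beta|\beta(x)\beta(wy)|^{k'_\beta}$
does not depend on $w$, so Proposition \ref{upper} gives $\|V(t)\|\le C$. By
(\ref{ray}),
\begin{equation}\label{V}
V_e'=\frac1t\sum_\beta k_\beta V_{s_\beta},\qquad
V_{s_\beta}'=-\delta_\beta V_{s_\beta}+\frac1t(AV)_{s_\beta}.
\end{equation}
Solve the second equation for $V_{s_\beta}$ and integrate by parts. This shows
that the integral of $V_{s_\beta}/t$ over any interval $[t',t'']$ is at most
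$C/(t'|\delta_\beta|)$ in modulus. Hence $V_e(t)$ tends to a limit
$\Theta_\infty(x,y)$, locally uniformly on $\Omega$, and (\ref{rate}) holds
with $\Theta_\infty$ in place of $c_k$.

Since $\re\delta_\beta>0$, the second equation in (\ref{V}) also shows that
$V_{s_\beta}(t)\to0$. By (\ref{sys}),
$$
\partial_\xi V_e=\sum_\beta k_\beta\frac{\beta(\xi)}{\beta(x)}V_{s_\beta}\to0 .
$$
Thus the holomorphic function $\Theta_\infty$ has zero derivative with respect
to $x$, and by symmetry also with respect to $y$. It is therefore constant on
$\Omega$, and for $k\ge0$ it equals $c_k$ by (\ref{rdj}). The convergence is
locally uniform in $k$. So $\Theta_\infty$, like $c_k$, is continuous for
$\re k\ge0$ and holomorphic for $\re k>0$, and the two agree throughout. \eop

The hypothesis of Theorem \ref{asym} holds for the pair $(ix,y)$ whenever $x$
and $y$ are real and regular, whichever chambers they lie in. In that case
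$$
\K(ix;y)=e^{i\inn{x}{y}}\prod_\beta\big(i\beta(x)\beta(y)\big)^{-k_\beta}
\Big(c_k+O\Big(\sum_\beta|\beta(x)\beta(y)|^{-1}\Big)\Big),
$$
with no restriction of either variable to a cone.

\subsection{The lower bound}

Here we leave the ray, and move $x$ to infinity in a direction close to
$\bar y$. Along this path the component $w=e$ grows fastest.

\begin{prop}\label{lower}
For all $x,y\in\cc^n$ we have $\|F(x,y)\|\ge cM(x,y)$.
\end{prop}
\pf Again we may assume that $x$ and $y$ are regular. The vector $y-wy$ is
orthogonal to the fixed space of $w$, and $1-w$ is invertible on the orthogonal
complement of that space. Hence $|\inn{\bar y}{y-wy}|\le C|y-wy|^2$. With
(\ref{conj}), this gives a constant $\theta_0\in(0,\pi/2)$ such that for
$|\theta|\le\theta_0$ the vector $\xi:=e^{i\theta}\bar y$ satisfies
\begin{equation}\label{cone}
\re\inn{\xi}{y-wy}\ge\frac14|y-wy|^2,\qquad w\in W .
\end{equation}
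Put $\sigma_\beta:=\beta(x)/\beta(\xi)$. Since $R$ is finite, we can choose
$\theta$ so that each $\sigma_\beta$ makes an angle at least $c$ with the
negative real axis. Then for $t\ge0$
\begin{equation}\label{sig}
\Big|\frac1{t+\sigma_\beta}-\frac1{t+|\sigma_\beta|}\Big|
\le\frac{C|\sigma_\beta|}{(t+|\sigma_\beta|)^2},
\end{equation}
and the right hand side has integral $C$ over $(0,\infty)$.

Let $g(t):=e^{-\inn{x+t\xi}{y}}F(x+t\xi,y)$ and
${\cal E}:=\sum_w|y-wy|^2|g_w|^2$. By (\ref{sys}),
$$
g'=\big(Z_\xi-\inn{\xi}{y}\big)g
-\sum_\beta\frac{k_\beta}{t+\sigma_\beta}(1-S_\beta)g .
$$
Using (\ref{cone}) and (\ref{sig}) we obtain
\begin{equation}\label{energy}
\frac12(\|g\|^2)'\le-\frac14{\cal E}
-\sum_\beta\frac{k'_\beta}{t+|\sigma_\beta|}\big((1-S_\beta)g,g\big)
+\epsilon(t)\|g\|^2,
\end{equation}
where $\epsilon\ge0$ and $\int_0^\infty\epsilon\,dt\le C$.

Set $a_\beta:=|\beta(y)|^{-2}$. For $t\le a_\beta$ we discard the term indexed
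by $\beta$ in (\ref{energy}), as (\ref{basic}) allows. For $t>a_\beta$ we use
$$
\sqrt2\,|\beta(y)|=|y-s_\beta y|\le|y-wy|+|y-s_\beta wy| .
$$
By the Cauchy--Schwarz inequality this implies
$|(S_\beta g,g)|\le(2a_\beta{\cal E})^{1/2}\|g\|$, and so
$$
\frac{k'_\beta}{t+|\sigma_\beta|}\,|(S_\beta g,g)|
\le\frac{{\cal E}}{4|R_+|}+\frac{Ca_\beta}{t^2}\|g\|^2 .
$$
The function $a_\beta/t^2$ has integral $1$ over $(a_\beta,\infty)$. Thus
integration of (\ref{energy}) gives, for $t$ larger than every $a_\beta$,
\begin{equation}\label{decay}
\|g(t)\|\le C\|g(0)\|\prod_\beta
\Big(\frac{a_\beta+|\sigma_\beta|}{t+|\sigma_\beta|}\Big)^{k'_\beta}
\le C\,\frac{\|g(0)\|}{m(x,y)}\prod_\beta\big(t|\beta(y)|^2\big)^{-k'_\beta}.
\end{equation}

On the other hand, (\ref{cone}) shows that Theorem \ref{asym} applies to
$(x+t\xi,y)$ for large $t$. Since
$\beta(\xi)\beta(y)=e^{i\theta}|\beta(y)|^2$, it gives
$$
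\lim_{t\to\infty}|g_e(t)|\prod_\beta\big(t|\beta(y)|^2\big)^{k'_\beta}
=|c_k|\,e^{\theta\,{\rm Im}\,\gamma}\ge c .
$$
Comparison with (\ref{decay}) shows that $\|g(0)\|\ge c\,m(x,y)$, as required.
\eop

The norm $\|F(x,y)\|$ is unchanged when $y$ is replaced by $wy$. Propositions
\ref{upper} and \ref{lower} therefore combine to give our main result.

\begin{thm}\label{main}
Let $W$ be any finite reflection group and let $\re k\ge0$. For all
$x,y\in\cc^n$ we have
$$
\max_{w\in W}|\K(x;wy)|\;\asymp\;\max_{w\in W}\;e^{\re\inn{x}{wy}}
\prod_\beta\big(1+|\beta(x)\beta(wy)|\big)^{-\re k_\beta}.
$$
\end{thm}

The maximum on the left cannot be omitted in general, since already in rank one
$\K$ has complex zeros when $k>0$.

\begin{cor}\label{deriv}
For every multi-index $\nu$ and all $x,y\in\cc^n$ we have
$$
|\partial_y^\nu\K(x;y)|+|\partial_y^\nu J(x;y)|\le C_\nu|x|^{|\nu|}\M(x,y).
$$
\end{cor}
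\pf The case $x=0$ is trivial. Otherwise, moving $y$ by $O(1/|x|)$ changes
$\M(x,y)$ by a bounded factor, and Cauchy's inequality applies. \eop

For $|x|=1$ we have
$1+|\beta(x)\beta(wy)|\ge c\,|\beta(x)|(1+|\beta(wy)|)$. So Corollary
\ref{deriv} contains the kernel bounds of refs.~\cite{langen,clww}, with the
roles of $x$ and $y$ interchanged.

\section{The real case}

In this section $k\ge0$ and the arguments are real. The roots with $k_\beta>0$
form a root system with the same kernel, so we may and do assume that $k>0$.
Let ${\cal C}$ be the open chamber defined by $R_+$. By invariance it suffices
to estimate $\K(x;wy)$ for $x,y\in\overline{\cal C}$ and $w\in W$.

\subsection{Estimates in every chamber}

For $x,y\in\overline{\cal C}$ put $D_w:=\inn{x}{y-wy}$. By a chain we mean a
sequence $w_0,\dots,w_r$ in $W$ such that each $w_{i+1}w_i^{-1}$ is a
reflection. Let $h:=|R_+|$.

\begin{lemma}\label{descent}
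Every $w$ is joined to $e$ by a chain of at most $h$ steps along which $D$ is
non-increasing. In particular $D_w\ge0$. Moreover $\M(x,y)\asymp M(x,y)$.
\end{lemma}
\pf If $w\ne e$, there is a simple root $\beta$ with $w^{-1}\beta$ negative.
Then $s_\beta w$ is shorter than $w$, and
$D_w-D_{s_\beta w}=-\beta(x)\beta(wy)\ge0$. Repeating this gives the chain. At
each of its steps $z$ changes by at most $D_w$, so Lemma \ref{blocks}(e) gives
$m(x,wy)\le C(1+D_w)^{h\gamma}m(x,y)$. Hence
$M(x,wy)\le Ce^{-D_w}(1+D_w)^{h\gamma}M(x,y)\le CM(x,y)$. \eop

Now define
\begin{equation}\label{lam}
\Lambda_w(x,y):=\max\;\prod_{i=0}^{r-1}\frac1{1+D_{w_i}},
\end{equation}
the maximum being over all chains with $w_0=w$ and $w_r=e$. Only chains without
repeated elements need be considered, so $\Lambda_w$ is the largest of finitely
many rational functions. For example
\begin{equation}\label{lam1}
\Lambda_e=1,\qquad\Lambda_{s_\beta}=\frac1{1+\beta(x)\beta(y)}.
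\end{equation}
The idea of weighting chains of reflections is due to Dziuba\'nski and Hejna
\cite{dh}. Their weights are built from the distances $|x-w_iy|$ instead of the
$D_{w_i}$.

\begin{thm}\label{real}
For $x,y\in\overline{\cal C}$ and $w\in W$ we have
$$
\K(x;wy)\;\asymp\;\frac{e^{\inn{x}{y}}}
{\prod_\beta\big(1+\beta(x)\beta(y)\big)^{k_\beta}}\;\Lambda_w(x,y).
$$
\end{thm}
\pf Let $g_w(t):=e^{-t\inn{x}{y}}\K(tx;wy)>0$ and $m:=m(x,y)$. Put $l:=h|W|$.
By Theorem \ref{main} and Lemma \ref{descent},
\begin{equation}\label{maxg}
\max_wg_w(t)\asymp m(tx,y)\asymp m\qquad\mbox{for }2^{-l}\le t\le1 .
\end{equation}
Integration of (\ref{ray}) gives, for $0<t'<t$,
\begin{equation}\label{duh}
g_w(t)=\Big(\frac{t'}{t}\Big)^\gamma e^{-(t-t')D_w}g_w(t')
+\int_{t'}^t\Big(\frac{\tau}{t}\Big)^\gamma e^{-(t-\tau)D_w}
\sum_\beta k_\beta\,g_{s_\beta w}(\tau)\,\frac{d\tau}{\tau}.
\end{equation}

Consider first the upper bound. Taking $t'=t/2$ in (\ref{duh}) we find
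\begin{equation}\label{step}
g_w(t)\le\frac{C}{1+tD_w}\max\Big\{g_v(\tau):\ t/2\le\tau\le t,\
v=w\mbox{ or }v=s_\beta w\mbox{ for some }\beta\Big\}.
\end{equation}
Apply this $l$ times, starting at $t=1$, and then use (\ref{maxg}). The result
is
$$
g_w(1)\le Cm\prod_{j=0}^{l-1}\frac1{1+D_{w_j}},
$$
where $w=w_0,\dots,w_{l-1}$ is a sequence which becomes a chain when
consecutive repetitions are deleted.

There is an index $i\le l-h$ such that $D_{w_j}\ge D_{w_i}$ for $i\le j<i+h$.
To find it, start from $i=0$ and move to an offending $j$ as long as there is
one. Each move advances by less than $h$ and strictly lowers $D$, so there are
fewer than $|W|$ moves. The last product is then at most
$$
(1+D_{w_i})^{-h}\prod_{j<i}(1+D_{w_j})^{-1}.
$$
This does not exceed $\Lambda_w$, as we see by following $w_0,\dots,w_i$ with
the chain of Lemma \ref{descent} from $w_i$ to $e$.

We turn to the lower bound. By (\ref{maxg}) there is a $v$ with
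$g_v(1/2)\ge cm$. By (\ref{step}) and (\ref{maxg}) we also have
$g_v(1/2)\le Cm/(1+D_v)$, so $D_v\le C$. The first term in (\ref{duh}) now
shows that $g_v\ge cm$ on $[1/2,1]$.

The second term in (\ref{duh}) carries a lower bound from any element $u$ of
$W$ to its neighbours. Indeed, if $g_u\ge\epsilon$ on $[t',1]$, where
$1/2\le t'<1$, then
$$
g_{s_\beta u}\ge\frac{c\,(1-t')\,\epsilon}{1+D_{s_\beta u}}
\qquad\mbox{on }[(1+t')/2,1].
$$
Apply this first along the chain of Lemma \ref{descent} from $v$ to $e$, on
which $D\le C$. Then apply it from $e$ to $w$, along the reverse of a chain
without repetitions which attains the maximum in (\ref{lam}). There are at most
$h+|W|$ steps, and we conclude that $g_w(1)\ge cm\Lambda_w$. \eop

\subsection{The Bessel function and the heat kernel}

Since $\Lambda_w\le\Lambda_e=1$, summation over $W$ proves the conjecture of
Graczyk and Sawyer for every reflection group.

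\begin{cor}\label{gs}
For $x,y\in\overline{\cal C}$ we have
$$
J(x;y)\asymp\K(x;y)\asymp e^{\inn{x}{y}}
\prod_\beta\big(1+\beta(x)\beta(y)\big)^{-k_\beta}.
$$
\end{cor}

The Dunkl heat kernel $p_t(x,y)$ is a constant multiple of
$t^{-\gamma-n/2}e^{-(|x|^2+|y|^2)/4t}\K(x/2t;y)$ \cite{ros98}. Theorem
\ref{real} thus gives upper and lower bounds with the same Gaussian factor.

\begin{cor}
For $t>0$, $x,y\in\overline{\cal C}$ and $w\in W$ we have
$$
p_t(x,wy)\asymp\frac{e^{-|x-y|^2/4t}\;\Lambda_w(x/t,y)}
{t^{n/2}\prod_\beta\big(t+\beta(x)\beta(y)\big)^{k_\beta}} .
$$
\end{cor}

We can also show that the error term in Theorem \ref{asym} is of the best
possible order.

\begin{prop}\label{exact}
For $x,y\in{\cal C}$ we have
$$
\log\frac{c_k}{\Theta(x,y)}\asymp
\sum_\beta\log\Big(1+\frac1{\beta(x)\beta(y)}\Big).
$$
In particular $\Theta(x,y)<c_k$, and $\Theta(x,y)\to c_k$ if and only if every
product $\beta(x)\beta(y)$ tends to infinity.
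\end{prop}
\pf By (\ref{V}), Theorem \ref{real} and (\ref{lam1}),
$$
\frac{d}{dt}\log\Theta(tx,y)=\frac1t\sum_\beta k_\beta
\frac{\K(tx;s_\beta y)}{\K(tx;y)}
\asymp\sum_\beta\frac1{t\,(1+t\beta(x)\beta(y))}.
$$
Now integrate over $[1,\infty)$ and use (\ref{rdj}). \eop

\subsection{The kernels of types $A$ and $B$}

For the symmetric group with $k=1/\alpha>0$ we have $\K=\K_A$ and
$c_k=\prod_{j=1}^n\Gamma(1+j/\alpha)/\Gamma(1+1/\alpha)$. Theorem \ref{main}
replaces the exponential bound of ref.~\cite{bf} by the exact order of
$\max_w|\K_A(x;wy)|$ for all complex arguments. Theorem \ref{real} gives the
order of $\K_A(x;y)$ for all real arguments. If $x_1>\dots>x_n$ and
$y_1>\dots>y_n$, and $\delta_{ij}:=(x_i-x_j)(y_i-y_j)$, then Proposition
\ref{exact} states that
$$
\K_A(x;y)=c_k\,e^{\inn{x}{y}-\epsilon}\prod_{i<j}\delta_{ij}^{-1/\alpha},
\qquad\epsilon\asymp\sum_{i<j}\log(1+\delta_{ij}^{-1}).
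$$
With $\epsilon$ omitted this is the asymptotic formula of ref.~\cite{bf}, whose
range of validity in the chamber is thereby determined exactly.

In type $B$ let $k=1/\alpha$ on the roots $\pm\varepsilon_i\pm\varepsilon_j$,
and $k=a+1/2>0$ on the roots $\pm\sqrt2\,\varepsilon_i$, where the
$\varepsilon_i$ are the standard basis vectors. Then $\K_B(x^2/2;y^2/2)$ is the
average of $\K(x;\sigma y)$ over all sign changes $\sigma$. To see this, note
that both functions are even in each $y_i$ and equal $1$ at $y=0$. Both are
eigenfunctions, with eigenvalue $x_i^2$, of the square of the $i$th Dunkl
operator in $y$ (for $\K_B$ this is \cite[Theorem 4.6]{bf}). The lowest
homogeneous term of their difference is therefore orthogonal to itself in
Dunkl's positive definite pairing \cite{dunkl91}, and so vanishes. Theorem
\ref{real} now gives, for $x_1\ge\dots\ge x_n\ge0$ and
$y_1\ge\dots\ge y_n\ge0$,
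$$
\K_B\Big(\frac{x^2}{2};\frac{y^2}{2}\Big)\asymp
\frac{e^{\inn{x}{y}}\,\prod_i(1+x_iy_i)^{-a-1/2}}
{\prod_{i<j}\big[\big(1+(x_i-x_j)(y_i-y_j)\big)
\big(1+(x_i+x_j)(y_i+y_j)\big)\big]^{1/\alpha}} .
$$

\end{document}
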